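# The magnetic Birkhoff conjecture for algebraic tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetic Birkhoff conjecture asserts that the disk is the only integrable billiard table in a constant nonzero magnetic field. We prove it for algebraic tables and for tables with entire support function. We assume only that invariant circles fill an arbitrarily thin collar of one regular boundary circle of the phase cylinder. For convex tables this covers every field strength. We also prove that a smooth arc with a rational first integral has constant curvature, and that an algebraic outer billiard integrable near its table is an ellipse.

## 1. Introduction

Let $\gamma$ be a smooth simple closed curve, oriented counterclockwise, with arclength $s$, unit tangent $\mathbf t=(\cos\tau,\sin\tau)$, inner normal $\mathbf n$ and curvature $\kappa=d\tau/ds$. A particle moves inside $\gamma$ along Larmor circles of signed curvature $\beta=1/r\neq0$ and reflects specularly. The billiard map acts on pairs $(s,\theta)$, where $\theta\in(0,\pi)$ is the angle from $\mathbf t$ to the outgoing velocity.

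Time reversal exchanges the two glancing circles $\theta=0,\pi$ and changes the sign of $\beta$. We therefore study $\theta=0$ and allow either sign of $\beta$. Call this circle *regular* if one of the following holds:

- $\kappa>\beta$ everywhere;
- $\kappa<\beta$ everywhere, and each Larmor circle with $\theta=0$ meets $\gamma$ only at its point of tangency.

The billiard map then extends smoothly to $\theta=0$ as the identity. A convex table has at least one regular glancing circle in every field. In the weak-field regime of [B12] and the strong-field regime of [BMS], both circles are regular.

An *invariant circle* is an invariant noncontractible Jordan curve. We call the billiard *integrable near the boundary* if, for every $\varepsilon>0$, the invariant circles contained in $\{0<\theta<\varepsilon\}$ cover some collar $\{0<\theta<\varepsilon'\}$. This holds whenever a neighborhood of the glancing circle is continuously foliated by invariant circles. In particular it holds for totally integrable billiards.

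### Previous results

Robnik and Berry [RB] observed numerically that a magnetic field destroys the integrability of the ellipse. Berglund and Kunz [BK] proved that KAM circles nevertheless survive near glancing. The conjecture that only the disk is integrable is stated in [BM]. Two kinds of rigidity theorem are known.

**Total integrability.** Bialy [B12] proved that, in a weak field, a table whose *whole* phase cylinder is filled by invariant circles is a disk. He lists the strong-field case as an open problem [A, Question 1 in his section]. (I have not been able to consult his recent related preprint [B26].)

**Polynomial integrals.** Bialy and Mironov [BM] and Bialy, Mironov and Shalom [BMS] excluded integrals polynomial in the velocity, for each noncircular table and all but finitely many weak or strong fields. Bhandari [Bh] removed the exceptional strong fields.

Neither kind of theorem excludes an integrable collar, or an analytic integral near glancing, even for the ellipse. For $\beta=0$, a proof of the near-boundary Birkhoff conjecture appears in the recent preprints [O1, O2], whose theorems concern ordinary billiards only.

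### New results

Call a regular real-analytic curve *algebraic* if a nonzero polynomial vanishes on it. No condition is placed on its degree or its complex singularities.

**Theorem 1.** *Let $\beta\ne0$, and suppose the magnetic billiard in $\gamma$ is integrable near a regular glancing circle. Assume that either*

*(a) $\gamma$ is algebraic, or*

*(b) $\gamma$ has positive curvature and its support function is entire.*

*Then $\gamma$ is a circle.*

This answers Bialy's strong-field question for these tables. It also shows that a noncircular ellipse is nonintegrable for every eccentricity and every nonzero field. The conjecture for arbitrary smooth tables is not proved here.

The mechanism is a local obstruction valid for every analytic arc. A *continuation* of such an arc is a connected Riemann surface $S$, containing a complex neighborhood of its parameter interval, to which $\gamma$ and $\mathbf t$ extend meromorphically. An algebraic arc has a compact continuation.

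**Theorem 2.** *Let $\gamma$ be an analytic arc with $\kappa(s_0)\neq\beta$. Suppose the magnetic billiard map has a nonconstant analytic first integral near the single point $(s_0,0)$. Then $\kappa$ omits the value $\beta$ on every continuation of $\gamma$. In particular, if $\gamma$ is algebraic, then $\kappa$ is constant.*

**Theorem 3.** *Let $\gamma$ be any connected smooth regular arc, and let $\beta\neq0$. If reflection in $\gamma$ preserves a nonconstant rational function of the Larmor center, then $\gamma$ has constant curvature.*

In both the weak and the strong regime, an integral polynomial in the velocity is a polynomial in the Larmor center ([BM]; [BMS, Theorems 2.3 and 2.4]). So Theorem 3 contains the theorem of [Bh] and also removes the exceptional weak fields of [BM].

The same proof applies to outer billiards. There, rigidity was known under total integrability [B24] and for polynomial or rational integrals [T, GS, G].

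**Theorem 4.** *Let $\gamma$ be an algebraic closed convex curve of positive curvature. If the outer billiard about $\gamma$ is integrable near the boundary, then $\gamma$ is an ellipse.*

### Method

Section 3 turns the invariant circles into an analytic integral. It uses a Newton scheme in which periodic orbits cancel the resonances, an idea used for ordinary billiards in [O1, O2]. We give a self-contained version. Section 4 continues the integral along the complexified table.

Near a complex point where $\kappa=\beta$, the magnetic billiard rescales to the outer billiard about a monomial curve. Glutsyuk [G] uses such rescalings for rational integrals. Our integral is only a germ, which requires two further ingredients: a classification of the monomial curves with a convergent integral (Section 5), and a bound on the radius of convergence that survives the rescaling (Section 6). Section 7 proves the theorems.

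## 2. The map near glancing

We treat both billiards together, on a continuation $S$. Put $R(s,\theta)=(s,-\theta)$ and define:

| | $\Pi(s,\theta)$ | $\Omega$ |
|---|---|---|
| magnetic | $\gamma+r(\cos\theta\,\mathbf n-\sin\theta\,\mathbf t)$ | $\sin\theta\,ds\wedge d\theta$ |
| outer | $\gamma+\theta\,\mathbf t$ | $\kappa\theta\,ds\wedge d\theta$ |

In the magnetic case $\Pi$ is the Larmor center. In both cases $\Omega$ is $R$-invariant and is a constant multiple of the pullback of the area form by $\Pi$. Write $\Gamma=\Pi(\cdot,0)$.

A point of $S$ is *regular* if $\gamma$ and $\mathbf t$ are holomorphic there, $ds\ne0$, and $\kappa\neq\beta$ (in the outer case, $\kappa\ne0$). The other points form a discrete set, so the regular points form a connected set.

Over a regular point, the Jacobian of $\Pi$ has a simple zero on $\theta=0$, and $\ker d\Pi$ is transverse to $\theta=0$. Thus $\Pi$ is a fold, with a holomorphic deck involution $\Sigma$. The billiard map is $T=R\Sigma$. It preserves $\Omega$ and satisfies $RTR=T^{-1}$. Computing $\ker d\Pi$ gives
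$$T(s,\theta)=\bigl(s+a(s)\theta+O(\theta^2),\ \theta+O(\theta^2)\bigr),$$
with $a=2/(\kappa-\beta)$ in the magnetic case and $a=2$ in the outer case.

Write $\Omega=(b(s)\theta+O(\theta^3))\,ds\wedge d\theta$. Following Lazutkin [L], set
$$y=(ab)^{1/3}\theta,\qquad dx=(ab)^{1/3}a^{-1}ds.$$
Then $R(x,y)=(x,-y)$ and $\Omega=(y+O(y^3))\,dx\wedge dy$. Invariance of $\Omega$ removes the quadratic term from the second component of $T$, so
$$T(x,y)=\bigl(x+y+O(y^2),\ y+O(y^3)\bigr).\tag{2.1}$$
Multiplying $\Omega$ by a constant rescales $x$ and $y$. For a nonzero constant $C_0$,
$$dx^3=C_0(\kappa-\beta)^2ds^3\ \text{ (magnetic)},\qquad dx^3=C_0\,\kappa\,ds^3\ \text{ (outer)}.\tag{2.2}$$

If $H=H_k(x)y^k+O(y^{k+1})$, then $H\circ T-H=H_k'y^{k+1}+O(y^{k+2})$. Hence:
$$\text{the leading coefficient in $y$ of a first integral is constant.}\tag{2.3}$$

**Lemma 2.1.** *If $T$ has a nonconstant holomorphic integral near $(s_0,0)$, with $s_0$ regular, then it has an integral $G=y^2+O(y^4)$ that is even in $y$. Moreover $G=F\circ\Pi$ with $F$ holomorphic, and $F$ determines both the curve $\Gamma$ and the form $dx$ on it.*

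*Proof.* By (2.3), subtracting a constant, rescaling and extracting a root gives an integral $h=y+O(y^2)$. Take $G=-h\cdot(h\circ R)$. It is invariant under $T$ and $R$, hence under $\Sigma$, so it descends through the fold. The curve $\Gamma$ is the zero set of $F$. Along it, $dx\wedge dF$ is a fixed constant multiple of the area form. ∎

We call such a $G$ a *normalized integral*.

## 3. Invariant circles give an analytic integral

**Proposition 3.1.** *If the table is analytic and the billiard is integrable near the boundary, then $T$ has a nonconstant analytic integral near $y=0$.*

Scale $x$ to have period $2\pi$. We conjugate $T$ analytically to $T_0(x,y)=(x+y,y)$.

### Preparation

Suppose that, for some $k\ge2$,
$$T=\bigl(x+y+f(x)y^k+O(y^{k+1}),\ y+g(x)y^{k+1}+O(y^{k+2})\bigr).$$
Passing to the coordinates $(x+u(x)y^{k-1},\,y+v(x)y^k)$ replaces $g$ by $g+v'$ and $f$ by $f+u'-v$. We can therefore make $g$ constant. The constant is zero, since otherwise $y$ would be strictly monotone along orbits on nearby invariant circles. Choosing the mean of $v$, and then $u$, removes $f$.

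We may thus assume $T=T_0+O(y^{K+1})$, where $K$ is a large absolute constant fixed below. Call these the *initial coordinates*. In them $\Omega=(y+O(y^2))\,dx\wedge dy$.

By hypothesis and reversibility, every real point near $y=0$, on either side, lies on a nearby invariant circle. By Birkhoff's theorem [H, Chapter I], invariant circles of an area-preserving twist map are Lipschitz graphs. Here the Lipschitz constant is at most $2$: since $DT$ is close to $DT_0$, a steeper secant would have its horizontal order reversed by $T$ or $T^{-1}$.

Consequently the following holds in any real coordinates $C^1$-close to the initial ones.

**(P)** *If $P$ is real and $P$, $T^qP-(2\pi p,0)$ have the same first coordinate, then they coincide, and $\det DT^q(P)=1$.*

Indeed, both points lie on one lifted invariant graph. The determinant is $1$ by invariance of $\Omega$, or by (2.1) on the glancing circle.

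### A division lemma

With $x\in\mathbb C/2\pi\mathbb Z$, let
$$D(\rho)=\{|\operatorname{Im}x|<\rho,\ |y|<\rho\},\qquad E(\rho)=D(\rho)\cap T_0^{-1}D(\rho).$$
Fix a small $\rho_0$. At each stage of the iteration we will have $\rho\in(\rho_0/2,\rho_0]$ and

- $T=T_0+(f,g)$, with $|f|,|g|\le\varepsilon$ on $E(\rho)$;
- $\Omega=m\,dx\wedge dy$, with $|m-y|\le\rho_0/4$ on $D(\rho)$.

These functions are holomorphic, and real at real points.

Given $\delta>0$, put $N=\lceil2\delta^{-1}\log(1/\varepsilon)\rceil$. Write $H\lesssim\varepsilon^j$ on $D$ (or on $E$) if $|H|\le N^C\varepsilon^j$ on $D(\rho-C\delta)$ (or on $E(\rho-C\delta)$). Here $C$ is an absolute constant, which may increase finitely many times. We assume $\rho-C\delta>\rho_0/2$ and $N^C\varepsilon^{1/2}\le1$. By Cauchy's estimates, differentiation preserves $\lesssim$.

Write $H=\sum H_k(y)e^{ikx}$ and $\nabla u=u\circ T_0-u$. A *resonance* is a pair $(k,y_*)$ with $0<|k|\le N$, $ky_*\in2\pi\mathbb Z$ and $|y_*|<\rho-C\delta$.

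**Lemma 3.2.** *Suppose $H\lesssim\varepsilon$ on $E$, and at every resonance*
$$|H_k(y_*)|\le N^C\varepsilon^2e^{-|k|(\rho-C\delta)}.\tag{3.1}$$
*Then there is $u=\sum_{0<|k|\le N}u_ke^{ikx}\lesssim\varepsilon$ on $D$, real if $H$ is, with $\nabla u-(H-H_0)\lesssim\varepsilon^2$ on $E$. If all the values in (3.1) vanish, then $(e^{iky}-1)u_k=H_k$.*

*Proof.* Decrease $\rho$ by $C\delta$, so that the hypotheses hold with no loss of width. Put $W_k(y)=\max(1,|e^{iky}|)$. Shifting the contour in $x$ gives
$$|H_k(y)|\le N^C\varepsilon\, e^{-|k|\rho}W_k(y).$$
Also $|e^{ikx}|W_k(y)\le e^{|k|\rho'}$ on $E(\rho')$.

Choose $\rho_k=\rho_{-k}\in[\rho-2\delta,\rho-\delta]$ so that $k\rho_k$ is at distance at least $\delta/2$ from $2\pi\mathbb Z$. Then $|e^{ik\zeta}-1|\ge\delta W_k(\zeta)/C$ on $|\zeta|=\rho_k$. Define
$$u_k(y)=\frac1{2\pi i}\oint_{|\zeta|=\rho_k}\frac{H_k(\zeta)\,d\zeta}{(e^{ik\zeta}-1)(\zeta-y)}.$$
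For $|y|<\rho-3\delta$ we get $|u_k|\le N^C\varepsilon e^{-|k|\rho}$, so $u\lesssim\varepsilon$ on $D$. The residue theorem gives
$$H_k(y)-(e^{iky}-1)u_k(y)=\sum_{|y_*|<\rho_k}H_k(y_*)\frac{e^{iky}-1}{ik(y-y_*)}.$$
There are at most $N$ terms, and each fraction has modulus at most $W_k(y)$. So the harmonics $0<|k|\le N$ contribute an error $\lesssim\varepsilon^2$ on $E$. The harmonics $|k|>N$ do too, since $e^{-N\delta}\le\varepsilon^2$. ∎

### The Newton step

*Resonant coefficients.* Let $(k,y_*)$ be a resonance, $q=|k|$ and $y_*=2\pi p/q$. For $|\operatorname{Im}x|<\rho-C\delta$ and $|y-y_*|\le2N\varepsilon$, the iterates $(x_j,y_j)=T^j(x,y)$ with $j\le q$ satisfy
$$(x_j,y_j)=(x+jy_*,y_*)+O(N^2\varepsilon),\qquad |x_q-x-qy|\le qN\varepsilon.$$
By Rouché's theorem, the equation $x_q=x+2\pi p$ has a unique solution $y=Y(x)$ in this disk. It is holomorphic in $x$ and real for real $x$. By (P), along $y=Y(x)$ we have
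$$\sum_{j<q}g(x_j,y_j)=0,\qquad\prod_{j<q}\det DT(x_j,y_j)=1$$
for real $x$, hence throughout the strip.

Now $\det DT-1-(f_x+g_y-g_x)\lesssim\varepsilon^2$. So the sums of $g$ and of $f_x+g_y-g_x$ over the points $(x+jy_*,y_*)$ are bounded by $N^C\varepsilon^2$ in the strip. Taking $k$-th Fourier coefficients shows that
$$g_k(y_*)\quad\text{and}\quad ikf_k(y_*)+g_k'(y_*)\quad\text{obey the bound (3.1).}\tag{3.2}$$
The case $q=1$, $p=0$ also gives a circle of fixed points.

*The mean of $g$.* The identity $(m\circ T)\det DT=m$ gives $\nabla m\lesssim\varepsilon$. Apply Lemma 3.2 to $\nabla m$, whose resonant coefficients vanish. Together with the tail estimate for $m$, this gives $m-m_0\lesssim\varepsilon$ on $D$.

Let $\Lambda=\int_0^ym\,dy$. The form $T^*(\Lambda\,dx)-\Lambda\,dx$ is closed. Its period is zero, as one sees on the circle of fixed points. Integrate it over real $x$, with $y$ fixed and complex. Cauchy's theorem in $x$ then gives
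$$\int_0^{2\pi}\bigl[\Lambda(x+y+f,\,y+g)-\Lambda(x+y+f,\,y)\bigr](1+f_x)\,dx=0.$$
Hence $m_0g_0\lesssim\varepsilon^2$. On $|y|=\rho-C\delta$ we have $|m_0|\ge\rho_0/4$, so the maximum principle gives $g_0\lesssim\varepsilon^2$.

*The conjugation.* Lemma 3.2 and (3.2) provide $v\lesssim\varepsilon$ with $\nabla v-g\lesssim\varepsilon^2$. Add a function of $y$ so that $v_0=-f_0$. At a resonance, the $k$-th coefficient of $\partial_y(\nabla v-g)$ is $ikv_k(y_*)-g_k'(y_*)$, so this number obeys (3.1). By (3.2), so does $(v+f)_k(y_*)$. A second application of the lemma gives $u\lesssim\varepsilon$ with $\nabla u-v-f\lesssim\varepsilon^2$.

For $\Phi=\mathrm{id}+(u,v)$ we obtain $T\Phi-\Phi T_0\lesssim\varepsilon^2$. Therefore $\Phi^{-1}T\Phi-T_0\lesssim\varepsilon^2$ on $E$, and the density $m$ changes by $\lesssim\varepsilon$ on $D$.

*Iteration.* Fix the final value of $C$, and take
$$\delta_n=2^{-n-3}\rho_0/C,\qquad\varepsilon_0=\rho_0^K,\qquad\varepsilon_{n+1}=\varepsilon_n^{3/2}.$$
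If $K$ is large in terms of $C$ and $\rho_0$ is small, then $N_n^C\varepsilon_n^{1/2}\le1$ for all $n$. The total change in $m$, and the $C^1$ distance of the accumulated conjugacy from the identity, are $O(\sum\varepsilon_n^{1/2})=O(\rho_0^2)$. So the inductive hypotheses and (P) persist.

The conjugacies converge on $D(\rho_0/2)$ to a map $\Psi$ with $T\Psi=\Psi T_0$, whose image contains the glancing circle. The function $y\circ\Psi^{-1}$ proves Proposition 3.1. ∎

## 4. Continuation of the integral

**Proposition 4.1.** *A normalized integral continues analytically, as a germ along $y=0$, over every path of regular points of $S$.*

*Proof.* It suffices to work in a chart $|x|<3\rho$ where (2.1) holds, and to continue $G$ from $0$ along a segment $[0,x_1]$ with $0<|x_1|<\rho$. Let $G$ be holomorphic, invariant and bounded by $M$ for $|x|<4\epsilon$, $|y|\le y_0$. Let $U$ be the $\epsilon$-neighborhood of the segment.

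Let $y\neq0$ lie on a short segment $I$ issuing from $0$ in the direction of $x_1$. For $x\in U$, choose $n\ge0$ with $|x-ny|<2\epsilon$. Since $n=O(1/|y|)$, formula (2.1) gives
$$T^{-n}(x,y)=\bigl(x-ny+O(y),\ y+O(y^2)\bigr).$$
The admissible $n$ are consecutive integers, so $G(T^{-n}(x,y))$ does not depend on the choice. It extends $G(\cdot,y)$ holomorphically to $U$, with the bound $M$.

Let $\zeta$ map $U$ conformally onto the unit disk with $\zeta(0)=0$, and write $G=\sum c_k(y)\zeta^k$. For some $L>1$ we have $|c_k|\le ML^k$ on $|y|\le y_0$, while $|c_k|\le M$ on $I$. The two-constants theorem gives
$$|c_k(y)|\le ML^{k\omega(y)},$$
where $\omega$ is the harmonic measure of $|y|=y_0$ in the disk slit along $I$. Since $\omega(y)\to0$ as $y\to0$, the series converges near every point of $U\times\{0\}$. Invariance, evenness and the leading term persist by the identity theorem. ∎

## 5. The monomial model

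For rational $\mu$ with $|\mu|>1$, put
$$w(t)=(1+\mu t)(1+t)^{-\mu},\qquad\text{so that}\qquad w'(t)=\mu(1-\mu)\,t\,(1+t)^{-\mu-1}.$$
As Section 6 shows, a homogeneous integral of the outer billiard about $B=A^\mu$ gives a solution of
$$(1+t)^\nu\,\phi(w(t))=(1-t)^\nu\,\phi(w(-t)),\qquad\nu=\tfrac23(1+\mu).\tag{5.1}$$

**Theorem 5.1.** *If a holomorphic germ $\phi$ with a simple zero at $1$ satisfies (5.1) near $t=0$, then $\mu=2$.*

### The case $\mu>1$

Write $1+t=\varrho e^{i\varphi}$. Then
$$\operatorname{Im}w=\varrho^{-\mu}\bigl[(\mu-1)\sin\mu\varphi-\mu\varrho\sin(\mu-1)\varphi\bigr].$$
Consider the Jordan domain
$$V=\Bigl\{0<\varphi<\frac\pi\mu,\quad0<\varrho<\frac{(\mu-1)\sin\mu\varphi}{\mu\sin(\mu-1)\varphi}\Bigr\}.$$
It lies in $|1+t|<1$, because $(\sin u)/u$ decreases on $(0,\pi)$. On $V$ the function $w$ has positive imaginary part and no critical points. On $\partial V$ it is real, except at $t=-1$, where it tends to infinity. So $w$ is a proper unramified map from $V$ to the upper half-plane, hence conformal.

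Let $t(w)$ be its inverse on the closed upper half-plane. On the closed lower half-plane use the conjugate branch. Each branch extends holomorphically across $\mathbb R\setminus\{1\}$, and $\operatorname{Re}t(w)<0$ for $w\ne1$.

On each half-plane set $f(w)=w(-t(w))$. Then $f(1)=1$ and
$$|f'(w)|=\Bigl|\frac{1+t}{1-t}\Bigr|^{\mu+1}<1,\qquad\text{so}\qquad|f(w)-1|<|w-1|\quad(w\ne1).$$
Equation (5.1) reads
$$\phi(w)=\Bigl(\frac{1-t(w)}{1+t(w)}\Bigr)^\nu\phi(f(w)).$$
If the Taylor series of $\phi$ at $1$ had a finite radius of convergence, this identity would continue $\phi$ across every point of the boundary circle. Hence $\phi$ is entire.

As $w\to\infty$ we have $t\to-1$. So $f(w)$ stays bounded and $|1+t|\asymp|w|^{-1/\mu}$, which gives $\phi(w)=O(|w|^{\nu/\mu})$. Since $\nu/\mu<4/3$, the function $\phi$ is a multiple of $w-1$.

Equation (5.1) now says that
$$\mu(1+t)^{\nu-\mu+1}-(\mu-1)(1+t)^{\nu-\mu}-(1+t)^\nu$$
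is even. This function is holomorphic at $t=1$, hence also at $t=-1$. Its lowest exponent $\nu-\mu=(2-\mu)/3$ must therefore be a nonnegative integer. This forces $\mu=2$.

### The case $\mu<-1$

Write $-\mu=m_1/m_2$ in lowest terms, with $m_1>m_2\ge1$. Put $n=m_1+m_2$ and $q=m_2/m_1\in(0,1)$. Up to a constant factor, $w^{m_2}$ is the polynomial
$$W(t)=(t+1)^{m_1}(t-q)^{m_2}.$$
Let $f$ now denote the germ tangent to the identity at $0$ with $W(f(t))=W(-t)$. Expansion gives $f(t)=t+\nu t^2+\cdots$, so $f\neq\mathrm{id}$. The function $w$ is monotone on $[-1,0]$ and on $[0,q]$, with range $[0,1]$ on both. Hence $f$ extends to an increasing analytic bijection $[0,1)\to[0,q)$.

The key fact is that an orbit segment is rationally determined by its endpoints.

**Lemma 5.2.** *For every $N\ge1$, the algebraic germs $t_j=f^j(t_0)$, $0\le j\le N$, belong to the field $\mathbb C(t_0,t_N)$.*

*Proof.* Call a solution of $W(t_{j+1})=W(-t_j)$, $0\le j<N$, a *chain*. Let $X$ be the irreducible curve of chains that contains our germ.

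*Step 1: chains at infinity.* We have $W(t)=(t+d)^n(1+O(t^{-2}))$, with $d=1-q\ne0$. Near infinity, the $n$ solutions of $W(t')=W(-t)$ are therefore
$$t'=\lambda(t-d)-d+O(1/t),\qquad\lambda^n=(-1)^n.$$
So a branch of chains over $t_0=\infty$ is determined by the numbers $\epsilon_j=\lim t_j/t_0$, which satisfy $\epsilon_j^n=(-1)^{nj}$. By induction,
$$t_N=\epsilon_N\Bigl(t_0-d\sum_{j<N}(\bar\epsilon_j+\bar\epsilon_{j+1})\Bigr)+O(1/t_0).$$
Thus the series $t_N(t_0)$ determines $\sum_j\epsilon_j$.

Put $\vartheta_j=\pi$ if $nj$ is odd, and $\vartheta_j=0$ otherwise. Among the roots of $\epsilon^n=(-1)^{nj}$, the number $e^{i\vartheta_j/n}$ is the unique maximizer of $\operatorname{Re}(e^{-i\pi/(2n)}\epsilon)$. Consequently the *extremal branch*, defined by $\epsilon_j=e^{i\vartheta_j/n}$ for all $j$, shares its series $t_N(t_0)$ with no other branch.

*Step 2: the extremal branch lies on $X$.* Using principal logarithms, put
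$$\mathcal R(t)=m_1\log(t+1)+m_2\log(t-q),\qquad\mathcal L(t)=m_1\log(t-1)+m_2\log(t+q).$$
We have $\mathcal L'=nt/((t-1)(t+q))$. So $\mathcal L$ is the Schwarz–Christoffel map of the upper half-plane onto the strip $0<\operatorname{Im}<n\pi$, slit along a horizontal ray at height $m_1\pi$. It maps $(1,\infty)$ onto $\mathbb R$. By reflection, $\mathcal L^{-1}$ is holomorphic on $|\operatorname{Im}|<m_1\pi$, with values in $\mathbb C\setminus(-\infty,1]$. Note that $m_1\ge2$.

For $\operatorname{Im}t>0$ we have
$$0<\operatorname{Im}\mathcal R(t)<\operatorname{Im}\mathcal L(t),\tag{5.2}$$
because $m_1>m_2$ and $[-1,1]$ subtends a larger angle at $t$ than $[-q,q]$. The inequalities are reversed for $\operatorname{Im}t<0$.

Starting from a real $t_k>q$, define the earlier entries of a chain by
$$t_j=\mathcal L^{-1}\bigl(\mathcal R(t_{j+1})+i(\vartheta_j-\vartheta_{j+1})\bigr).\tag{5.3}$$
If $n$ is even, all these entries are real. If $n$ is odd, (5.2) shows inductively that $\operatorname{Im}\mathcal L(t_j)$ and $\operatorname{Im}\mathcal R(t_j)$ lie in $[0,\pi]$ for odd $j$, and in $[-\pi,0]$ for even $j$. So (5.3) is always defined. Define the later entries by $t_j=f^{j-k}(t_k)$.

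This gives analytic arcs of chains $X_k$, parametrized by

- $t_0\in(0,1)$ for $k=0$;
- $t_k\in(q,1)$ for $0<k<N$;
- $t_N\in(q,\infty)$ for $k=N$.

The arc $X_0$ lies on $X$. By (5.3), the arc $X_N$ runs to infinity along the extremal branch.

The end $t_{k-1}\to1$ of $X_{k-1}$ and the end $t_k\to q$ of $X_k$ converge to the same chain. Near that chain, on both arcs, the earlier entries are the same holomorphic functions of $t_{k-1}$, and the later entries are the same holomorphic functions of $t_k$. The remaining equation has the form
$$(t_k-q)^{m_2}\cdot\text{unit}=(t_{k-1}-1)^{m_1}\cdot\text{unit}.$$
It defines an irreducible germ, since $\gcd(m_1,m_2)=1$. Hence all the arcs $X_k$ lie on $X$.

*Step 3: conclusion.* The extremal branch embeds $\mathbb C(X)$ in the field of Puiseux series in $1/t_0$. If $\mathbb C(X)\neq\mathbb C(t_0,t_N)$, a different embedding agrees with it on $t_0$ and $t_N$. This contradicts Step 1. ∎

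Now suppose (5.1) holds. Write its left side as $h(t)^2$, where $h$ is odd with a simple zero. Then
$$\omega=\frac{t\,dt}{h(t)^3}=\text{const}\cdot\frac{dw}{\phi(w)^{3/2}}.$$
The first expression shows that $\omega$ has no residue and changes sign under $t\mapsto-t$. The second shows that it changes sign under the local deck involution of $w$. The germ $f$ is the composition of these involutions, so $f^*\omega=\omega$.

A primitive $\chi$ of $\omega$ has a simple pole at $0$, and $\chi\circ f-\chi$ is constant. The constant is nonzero because $f\ne\mathrm{id}$, and we scale it to $1$. The inverse $\Theta$ of $\chi$ is holomorphic on some $\{|z|>z_0\}\cup\{\infty\}$, and $\Theta(z+1)=f(\Theta(z))$ for large $z$.

Take $N>2z_0$. By Lemma 5.2 there is a rational function $Q$ with
$$\Theta(z)=Q\bigl(\Theta(z-N),\Theta(z+N)\bigr)$$
for large $z$. The right side is meromorphic in the strip $|\operatorname{Re}z|<N-z_0$, which contains the disk $|z|\le z_0$. So $\Theta$ extends to a rational function.

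This function is nonconstant and vanishes at infinity, so it has a finite pole. But $W(\Theta(z+1))=W(-\Theta(z))$ and $W$ is a polynomial. The set of poles is therefore invariant under $z\mapsto z+1$, which is impossible. Theorem 5.1 is proved. ∎

## 6. Singular points

Let $a_1<a_2$ be nonzero integers, and let $\xi$ be a local coordinate centered at a point of $S$. We say that the point has *type* $(a_1,a_2)$ if, after a substitution $\theta=k(\xi)\eta$ with $k$ meromorphic,
$$\Pi=\bigl(\xi^{a_1}(1+a_1\eta+\xi h_1),\ \xi^{a_2}(1+a_2\eta+\xi h_2)\bigr).\tag{6.1}$$
Here $h_1,h_2$ are holomorphic near $\{0\}\times\mathbb C$. The coordinates $(A,B)$ on the plane are either affine or, if $a_1>0$, any local holomorphic coordinates centered at $\Gamma(0)$.

**Proposition 6.1.** *Suppose a normalized integral exists at some regular point of $S$. Consider a point of type $(a_1,a_2)$ with $a_1+a_2>0$. Then $a_2=2a_1$. Moreover the Lazutkin parameter $x$ has a finite limit there, which we take to be $0$, and $\Gamma$ is a single-valued holomorphic function of $x$ near $0$.*

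*Proof.* **Step 1: coordinates.** Replace $\xi$ by $\epsilon\xi$ in (6.1), and divide the components by $\epsilon^{a_1}$ and $\epsilon^{a_2}$. The resulting maps are holomorphic in $\epsilon$. At $\epsilon=0$ the map is still a fold near $(\xi,\eta)=(1,0)$, with Jacobian $a_1a_2(a_1-a_2)\xi^{a_1+a_2-1}\eta$. So the deck involution is holomorphic in $\epsilon$ too. This gives
$$T(\xi,\eta)=\bigl(\xi\,U_1(\xi,\eta),\ \eta\,U_2(\xi,\eta)\bigr),$$
with $U_1,U_2$ holomorphic near $(0,0)$ and $U_1(0,\eta)=1+2\eta+\cdots$.

Put $\sigma=(a_1+a_2)/3>0$. The formulas of Section 2, applied in the coordinates $(\xi,\eta)$, show that $x$ and $y/\eta$ are $\xi^\sigma$ times units. Rescale $\Omega$, and multiply $\xi$ and $\eta$ by functions of $\xi$ equal to $1$ at $0$. This preserves the form (6.1) and lets us assume
$$x=\xi^\sigma,\qquad y=2\sigma x\eta.$$
We regard $x$ as a point of the universal cover $\widetilde{\mathbb C^*}$. The ratios $(x\circ T)/x$ and $(y\circ T)/y$ are holomorphic in $(\xi,\eta)$ near $(0,0)$. So (2.1) sharpens to
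$$T(x,y)=\bigl(x+y+O(y^2/x),\ y+O(y^3/x^2)\bigr),\tag{6.2}$$
uniformly for $0<|x|\le3\ell$ and $|y/x|$ small, for some $\ell>0$.

By Proposition 4.1, a normalized integral $G$ is defined near $y=0$ over this whole part of $\widetilde{\mathbb C^*}$.

**Step 2: a scale-invariant bound.** We claim that there is $c>0$ such that, on every bounded range of $\arg x$ and for all small $|x|$,
$$G\text{ is holomorphic for }|y|<c|x|,\qquad\text{and }|G|\le C|y|^2\text{ there.}\tag{6.3}$$

Let $0<|y|<c|x|$ and $|\arg(y/x)|<2\pi/3$. Then $|x+jy|\ge(|x|+j|y|)/2$ for $j\ge0$. As long as $j|y|\le\ell$, the iterates satisfy
$$|y_j-y|\le|y|/20,\qquad|x_j-x-jy|\le j|y|/10.$$
This follows by induction if $c$ is small. Indeed, these bounds imply $|x_j|\ge(|x|+j|y|)/3$. By (6.2), each new error in $x$ is then $O(c|y|)$, and the total error in $y$ is at most
$$C\sum_{j\ge0}\frac{|y|^3}{(|x|+j|y|)^2}=O(c|y|).$$
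Along the orbit, $\arg x_j$ differs from $\arg x$ by less than $\pi$.

When $\ell/2<j|y|<\ell$, the point $x_j$ lies in a fixed compact subset of $\widetilde{\mathbb C^*}$. Over that set, $G$ is holomorphic and $O(y^2)$ on a fixed disk in $y$. So for small $|x|$, the value $G(x_j,y_j)$ is defined, is independent of $j$ in this range, and is $O(y^2)$.

This value is holomorphic in $(x,y)$. It equals $G(x,y)$ when $y$ is small enough in terms of $x$, since the whole orbit segment then lies in the domain of $G$. Thus $G$ extends to the sector $|\arg(y/x)|<2\pi/3$. By evenness it extends to the opposite sector. Both components of the overlap reach $y=0$, so the two extensions agree. This proves (6.3).

**Step 3: the limit.** Rescale $(x,y)$ by $\epsilon>0$, and rescale the plane accordingly. Call the resulting maps $\Pi_\epsilon$ and $T_\epsilon$, and put $G_\epsilon(x,y)=\epsilon^{-2}G(\epsilon x,\epsilon y)$. Set
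$$\alpha_i=a_i/\sigma,\qquad\mu=a_2/a_1,\qquad t=\alpha_1y/(2x).$$
Then $|\mu|>1$, $2/\alpha_1=\nu$, and
$$\Pi_\epsilon\longrightarrow\Pi_*=\bigl(x^{\alpha_1}(1+t),\ x^{\alpha_2}(1+\mu t)\bigr).$$
By (6.3) and Montel's theorem, a subsequence of $G_\epsilon$ converges on $\{|y|<c|x|\}$. The limit $G_*$ is a normalized integral of the limit map $T_*$, and $|G_*|\le C|y|^2$ on each bounded range of $\arg x$.

Only one integral has these properties. By (2.3), a nonzero difference of two of them would begin with a nonzero constant times $y^k$, where $k>2$. Cauchy's estimate bounds that constant by $C_k|x|^{2-k}$, which tends to $0$ as $|x|\to\infty$.

So $G_*$ is homogeneous of degree $2$ in $(x,y)$. Writing $\Pi_*=(A,B)$, we see that $G_*A^{-\nu}$ depends only on $t$, and that $BA^{-\mu}=w(t)$. Both functions are invariant under the deck involution of $\Pi_*$, which sends $t$ to $-t+O(t^2)$. Therefore
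$$G_*=x^2(1+t)^\nu\phi(w(t)),$$
where $\phi$ is holomorphic with a simple zero at $1$. Evenness of $G_*$ is equation (5.1). Theorem 5.1 gives $\mu=2$.

**Step 4: single-valuedness.** Now
$$\Pi_*(x,y)=(x+y/2,\ x^2+xy),\qquad T_*(x,y)=(x+y,y).$$
The statements in this step concern fixed compact sets and all sufficiently small $\epsilon$.

If $|\arg(y/x)|<2\pi/3$, the segment $[x,x+y]$ avoids $0$. The implicit function theorem, applied to $\Pi_\epsilon(x',-y')=\Pi_\epsilon(x,y)$, then continues $T_\epsilon$ to $(x,y)$ as a map close to $T_*$. A bounded number of iterates of $T_*$ carries $(x,y)$ into $\{|y|<c|x|/2\}$. By invariance and evenness, as in Step 2, $G_\epsilon$ extends to any given compact subset of $\widetilde{\mathbb C^*}\times\mathbb C$.

The map $\Pi_*$ is a local biholomorphism where $y\ne0$, and a fold where $y=0$. So near each point $(x,y)$ we can write $G_\epsilon=F_{x,y}\circ\Pi_\epsilon$, with $F_{x,y}$ holomorphic on a neighborhood of $\Pi_*(x,y)$ independent of $\epsilon$.

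Let $x,x'\in\widetilde{\mathbb C^*}$ have distinct projections to $\mathbb C$. Then $\Pi_*(x,x'-x)=\Pi_*(x',x-x')$, and
$$F_{x,\,x'-x}=F_{x',\,x-x'}.$$
For $x'$ near $x$, this identity is the invariance of $G_\epsilon$ under the deck involution. It follows for every such pair by analytic continuation along a path, since these pairs form a connected manifold.

Take $x'=e^{\pi i}$, and $x=1$ or $x=e^{2\pi i}$. We obtain $F_{1,-2}=F_{e^{2\pi i},-2}$. Continuing along $y\in[-2,0]$ gives $F_{1,0}=F_{e^{2\pi i},0}$. By Lemma 2.1, the curve $\Gamma$ and the form $dx$ return to themselves after one turn of $x$.

On $\Gamma$ we have $A=x(1+O(\xi))$. So $B$ and $dx/dA$ are bounded Puiseux series in $A$ that are unchanged by one turn of $A$. They are therefore holomorphic in $A$, and $dx/dA=1$ at $A=0$. Hence $A$ and $B$ are holomorphic in $x$. ∎

## 7. Proofs of the theorems

Near any point of $S$, suitable affine coordinates on the plane give
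$$\Gamma=\bigl(\xi^{a_1}(1+O(\xi)),\ \xi^{a_2}(1+O(\xi))\bigr),\qquad a_1<a_2,\quad a_1a_2\ne0.\tag{7.1}$$
Indeed, the span of $1$ and the two components of $\Gamma$ has a basis that contains $1$ and whose members have distinct orders. This requires only that $\Gamma$ does not lie in a line. Write $\partial=\xi\,d/d\xi$. Then $\det(\partial\Gamma,\partial^2\Gamma)$ has order exactly $a_1+a_2$.

### Proof of Theorem 2

Lemma 2.1 gives a normalized integral. Suppose $\kappa=\beta$ at a point $\xi=0$ of $S$. Put
$$d\psi=d\tau-\beta\,ds=(1-\beta/\kappa)\,d\tau.$$
Since $e^{i\tau}$ is meromorphic, $\partial\tau$ is holomorphic. Thus $\partial\psi/\partial\tau$ and $\partial\psi$ both vanish at $\xi=0$.

From $\Gamma=\gamma+r\mathbf n$ we get
$$\partial\Gamma=-r\,\partial\psi\,\mathbf t,\qquad\partial^2\Gamma=\frac{\partial^2\psi}{\partial\psi}\,\partial\Gamma-r\,\partial\psi\,\partial\tau\,\mathbf n.$$
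Hence $\det(\partial\Gamma,\partial^2\Gamma)=r^2(\partial\psi)^2\partial\tau$. This function vanishes at $0$ but not identically. So (7.1) holds with $a_1+a_2>0$.

Substitute $\theta=\eta\,\partial\psi$ in $\Pi=\Gamma-r\sin\theta\,\mathbf t-r(1-\cos\theta)\mathbf n$:
$$\Pi=\Gamma+\frac{\sin\theta}{\partial\psi}\,\partial\Gamma+\frac{\partial\psi}{\partial\tau}\cdot\frac{1-\cos\theta}{(\partial\psi)^2}\Bigl(\partial^2\Gamma-\frac{\partial^2\psi}{\partial\psi}\,\partial\Gamma\Bigr).$$
This equals $\Gamma+(\eta+O(\xi))\,\partial\Gamma+O(\xi)\,\partial^2\Gamma$, so the point has type $(a_1,a_2)$. By Proposition 6.1, $\Gamma$ is holomorphic in $x$ at $x=0$.

Let primes denote $d/dx$, and let $\Gamma_1,\Gamma_2$ be the Euclidean components of $\Gamma$. Then
$$r^2\psi'^2=\Gamma_1'^2+\Gamma_2'^2,\qquad e^{2i\tau}=\frac{\Gamma_1'+i\Gamma_2'}{\Gamma_1'-i\Gamma_2'}.$$
So $\psi'^2$ is holomorphic, and $\tau'$ is meromorphic with at most a simple pole. By (2.2), $s'=1/(C_0\psi'^2)$, and therefore
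$$\tau'=\psi'+\frac{\beta}{C_0\psi'^2}.\tag{7.2}$$
It follows that $\psi'$ is single-valued, hence holomorphic. Since $\kappa-\beta=C_0\psi'^3$ tends to $0$, we have $\psi'(0)=0$. As $\beta\neq0$, equation (7.2) gives $\tau'$ a pole of order at least two. This is a contradiction.

If $\gamma$ is algebraic, take $S$ compact. A meromorphic function on $S$ that omits a value is constant. ∎

### Proof of Theorem 1

Proposition 3.1 provides an analytic integral. In case (a), Theorem 2 shows that $\kappa$ is constant.

In case (b), take $S=\mathbb C$ with parameter $\tau$. The radius of curvature $ds/d\tau$ is entire, and it omits $r$ by Theorem 2. We show that it also omits $0$.

At a zero, apply a complex rigid motion so that $\gamma(0)=0$ and $\mathbf t=(\cos\xi,\sin\xi)$. Then $s=c\,\xi^j(1+O(\xi))$ with $c\ne0$ and $j\ge2$, and
$$\gamma=\Bigl(c\,\xi^j(1+O(\xi)),\ \tfrac{cj}{j+1}\,\xi^{j+1}(1+O(\xi))\Bigr).$$
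With $\theta=\xi\eta$, the center $\Pi=\gamma+r(-\sin(\xi+\theta),\cos(\xi+\theta))$ satisfies
$$-\Pi_1/r=\xi\bigl(1+\eta+O(\xi)\bigr),\qquad\Pi_1^2+\Pi_2^2-r^2=-\tfrac{2rc}{j+1}\,\xi^{j+1}\bigl(1+(j+1)\eta+O(\xi)\bigr).$$
The left sides are local coordinates centered at $\Gamma(0)=(0,r)$. So the point has type $(1,j+1)$ with $j+1\ge3$, contrary to Proposition 6.1.

By Picard's theorem, the radius of curvature is constant. ∎

### Proof of Theorem 3

Let $F$ be the rational function, so that $F\circ\Pi$ is even in $\theta$. Suppose $d\kappa/ds\neq0$ on a subarc. After shrinking the subarc, and replacing $F$ by $1/F$ if necessary, we may assume that $\kappa\ne\beta$ on it and that $F$ is holomorphic along $\Gamma$.

Differentiating in $\theta$ at $\theta=0$ gives $dF(\mathbf t)=0$ along $\Gamma$. Since $\Gamma$ is a regular arc tangent to $\mathbf t$, the function $F$ is constant on it. A smaller subarc of $\Gamma$ is therefore analytic and algebraic, and so is its parallel curve $\gamma=\Gamma-r\mathbf n$.

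The function $F\circ\Pi$ is a nonconstant analytic integral there. By Theorem 2, $\kappa$ is constant on this subarc, a contradiction. ∎

### Proof of Theorem 4

Proposition 3.1 and Lemma 2.1 give a normalized integral. Take $S$ compact. With $\theta=\eta\,\partial s$ we have $\Pi=\gamma+\eta\,\partial\gamma$, so by (7.1) every point of $S$ has a type $(a_1,a_2)$.

By (2.2), $x$ is a multiple of affine arclength. Hence $k=\det(\gamma_{xx},\gamma_{xxx})$ is a multiple of the affine curvature. Since $dx$ is defined up to a cube root of unity, $k^3$ is a meromorphic function on $S$. Put $\sigma=(a_1+a_2)/3$.

- If $\sigma>0$, then $\gamma$ is holomorphic in $x$ by Proposition 6.1, so $k$ is bounded near the point.
- If $\sigma\le0$, use $d/dx=\xi^{-\sigma}\cdot\text{unit}\cdot\partial$. This gives $k=O(\xi^{a_1+a_2-5\sigma})=O(\xi^{-2\sigma})$, which is again bounded.

So $k^3$ has no poles and is constant. A closed curve of constant affine curvature is an ellipse. ∎

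## References

[A] B. Albach et al., *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.

[B12] M. Bialy, *On totally integrable magnetic billiards on constant curvature surface*, Electron. Res. Announc. Math. Sci. 19 (2012); arXiv:1208.2455.

[B24] M. Bialy, *Integrable outer billiards and rigidity*, J. Mod. Dyn. 20 (2024).

[B26] M. Bialy, *Magnetic billiards: duality and magnetic Radon property*, arXiv:2610.33782.

[Bh] D. Bhandari, *Polynomial rigidity of strong-field magnetic billiards*, arXiv:2609.18937.

[BK] N. Berglund and H. Kunz, *Integrability and ergodicity of classical billiards in a magnetic field*, J. Stat. Phys. 83 (1996).

[BM] M. Bialy and A. E. Mironov, *Algebraic non-integrability of magnetic billiards*, J. Phys. A 49 (2016); arXiv:1605.03372.

[BMS] M. Bialy, A. E. Mironov and L. Shalom, *Magnetic billiards: non-integrability for strong magnetic field; Gutkin type examples*, J. Geom. Phys. 154 (2020); arXiv:2001.02119.

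[G] A. Glutsyuk, *On rationally integrable planar dual and projective billiards*, arXiv:2112.07056.

[GS] A. Glutsyuk and E. Shustin, *On polynomially integrable planar outer billiards and curves with symmetry property*, Math. Ann. 372 (2018).

[H] M. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau*, Vol. 1, Astérisque 103–104 (1983).

[L] V. F. Lazutkin, *The existence of caustics for a billiard problem in a convex domain*, Math. USSR Izv. 7 (1973).

[O1] OpenAI, *Continuous phase foliations create analytic caustic collars*, preprint, github.com/openai/math, September 2026.

[O2] OpenAI, *Rigidity of smooth billiards with a continuous caustic collar*, preprint, github.com/openai/math, September 2026.

[RB] M. Robnik and M. V. Berry, *Classical billiards in magnetic fields*, J. Phys. A 18 (1985).

[T] S. Tabachnikov, *On algebraically integrable outer billiards*, Pacific J. Math. 235 (2008).
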